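\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{abstract}
We prove that every coherent right-angled Artin group is profinitely rigid in the absolute sense. We prove the same for every graph product, over a chordal graph, of irreducible affine Coxeter groups of rank at least three. The main step recovers, in an arbitrary finitely generated residually finite group with the same finite quotients, splittings over virtually abelian subgroups of any rank.
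\end{abstract}

\title[Profinite rigidity over chordal graphs]{Profinite rigidity of coherent right-angled Artin groups and of chordal products of affine Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A finitely generated (f.g.) residually finite group $G$ is \emph{profinitely rigid} if every f.g. residually finite group $\Lambda$ with $\wh\Lambda\cong\wh G$ is isomorphic to $G$. We always use the term in this absolute sense. The difficulty is that nothing is known about $\Lambda$ in advance: it need not be finitely presented or linear, and it comes with no action on a space. The first rigid groups containing a nonabelian free group were found only in \cite{BMRS}.

Paolini and Sklinos \cite{PS} proved that irreducible affine Coxeter groups are profinitely rigid. Independently, Corson, Hughes, M\"oller and Varghese \cite{CHMVa} proved this for their direct products as well. The proof in \cite{PS} goes through first-order rigidity and a theorem of Oger on virtually abelian groups. That route closes as soon as one leaves this class, since already the free group $F_2$ is not first-order rigid.

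For right-angled groups the available theorems are relative ones. Right-angled Artin groups are distinguished from each other by their finite quotients \cite{KW}, and from all other Artin groups \cite{Liu}. Right-angled Coxeter groups are distinguished from all other Coxeter groups \cite{CHMVb}. Absolute rigidity can fail: the right-angled Artin group $F_2\times F_2$ of a square is not rigid \cite{PT, CHMVb}.

A finite graph is \emph{chordal} if it has no induced cycle of length at least four. By a theorem of Droms, these are the graphs whose right-angled Artin groups are coherent. Our first result is:

\begin{theorem}\label{thmA}
Every coherent right-angled Artin group is profinitely rigid.
\end{theorem}

A graph product of Coxeter groups is again a Coxeter group, and the same method gives:

\begin{theorem}\label{thmB}
Every graph product, over a finite chordal graph, of irreducible affine Coxeter groups of rank at least $3$ is profinitely rigid.
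\end{theorem}

The case of one vertex is due to \cite{PS} and that of a complete graph to \cite{CHMVa}, and we use both. For all other graphs these groups contain nonabelian free groups. They include one-ended irreducible Coxeter groups of arbitrarily large virtual cohomological dimension. We do not treat infinite dihedral vertex groups, and we do not decide whether the Artin group of a cycle of length at least five is rigid.

For a graph without edges, Theorem~\ref{thmA} says that free groups are profinitely rigid. This is Remeslennikov's question, recorded as open in \cite{JSZ}. Much of the work for that case is done by two recent preprints on parafree groups \cite{Para, Pronil}, on which both theorems depend. What has to be added to them is Proposition~\ref{virtualH2}. Most of the paper deals with what is new when the graph has edges: one must find, inside $\Lambda$, abelian subgroups and splittings over them which are visible only in $\wh\Lambda$. The closest results we know \cite{Wil, JSZ} detect free products, and assume that the group is already a graph of virtually free groups with virtually cyclic edge groups.

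The plan is as follows. Killing suitable $n$-th powers in $G$ gives a virtually free group $B_n$. In Section~\ref{quotients} we show that the image of $\Lambda$ in $\wh{B_n}$ is virtually free too. The idea of passing to a pro-$p$ image and comparing $\ell^2$-Betti numbers is due to Jaikin-Zapirain \cite{Jai}. In Section~\ref{splittings} we let $n$ grow and obtain actions on real trees, as in the theory of limit groups. Since $\Lambda$ is not known to be finitely presented, the usual accessibility theorems do not apply. We replace them by a maximality argument and an Euler characteristic count. In Section~\ref{rigidity} we identify the resulting graph of groups.

\section{Preliminaries}

\begin{definition}
The \emph{graph product} of groups $G_v$ over a finite graph $\Gamma$ is their free product modulo the relations $[G_v,G_w]=1$ for adjacent $v,w$. For a set $X$ of vertices, $G_X$ is the retract generated by the $G_v$ with $v\in X$. We write $\lk X$ for the set of vertices adjacent to all of $X$, and $\st v=\{v\}\cup\lk v$.
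\end{definition}

A chordal graph has a \emph{clique tree}: a tree whose vertices are the maximal cliques $C$, in which the cliques containing any given vertex of $\Gamma$ span a subtree. An edge $e$ joining $C$ and $C'$ carries the \emph{separator} $S_e=C\cap C'$, which may be empty. The graph product is the fundamental group of the tree of groups with vertex groups $G_C$ and edge groups $G_{S_e}$. A vertex of $\Gamma$ is \emph{simplicial} if it lies in only one maximal clique. A non-simplicial $v\in C$ has two non-adjacent neighbours, and lies in $S_e$ for some edge $e$ at $C$.

A graph of groups is \emph{reduced} if no edge with distinct endpoints has the same group as one of them. In a reduced graph of finite groups, the vertex groups represent the conjugacy classes of maximal finite subgroups without repetition. A \emph{splitting} is always nontrivial.

\begin{fact}[see \cite{Rib}]\label{vfree}
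Let $B$ be the fundamental group of a finite graph of finite groups.
\begin{enumerate}[(1)]
\item The f.g. subgroups of $B$ are separable.
\item Every finite subgroup of $\wh B$ is conjugate into a vertex group. Finite subgroups of $B$ which are conjugate in $\wh B$ are conjugate in $B$.
\item A finite subgroup of $\wh B$ with infinite normalizer is conjugate into an edge group.
\item The centralizer in $\wh B$ of $b\in B$ is the closure of its centralizer in $B$.
\end{enumerate}
\end{fact}

A group is \emph{parafree of rank $r$} if it is residually nilpotent and has the same lower central quotients as $F_r$.

\begin{fact}[{\cite[Theorem 1.1]{Para}, \cite[Theorem B]{Pronil}}]\label{parafree}
A f.g. parafree group $H$ has $H_2(H;\Z)=0$ and cohomological dimension at most $2$. It is hyperbolic and virtually compact special.
\end{fact}

\begin{fact}[\cite{HW, Wise, AGM}]\label{special}
A hyperbolic virtually compact special group has a finite index subgroup $H$ with the following properties. The quasiconvex subgroups of $H$ are separable, and are retracts of finite index subgroups. Moreover, $H$ can be cut down to trivial groups by finitely many successive splittings, each over a malnormal quasiconvex subgroup of the group being split.
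\end{fact}

\begin{fact}[cf. \cite{RR}]\label{modules}
If $B$ is f.g. and virtually free, then every finitely presented $\F_2[B]$-module $M$ is residually finite.
\end{fact}

\begin{proof}
We may assume that $B$ is free. Let $M_R$ be the span of the translates of the generators of $M$ by words of length at most $R$. Each basis element of $B$ induces a partial linear bijection of $M_R$, which we extend to an automorphism. For large $R$ the resulting finite module satisfies the relations of $M$. So there is a homomorphism from $M$ to it which is the identity on $M_R$.
\end{proof}

\begin{fact}[{\cite[Theorem 5.1]{Gui}}]\label{rips}
Let a f.g. group $V$ act minimally and nontrivially on a real tree, and let $\mathcal H$ be a finite family of subgroups, each fixing a point. Suppose that the arc stabilizers are f.g. and satisfy the ascending chain condition. Then one of the following holds:
\begin{enumerate}[(1)]
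\item $V$ splits relative to $\mathcal H$ over the stabilizer of an unstable arc or of an infinite tripod;
\item the action decomposes as a graph of actions, each of which is simplicial, axial (on a line, with dense orbits), or of Seifert type (modulo its kernel, dual to an arational measured foliation on a compact $2$-orbifold).
\end{enumerate}
\end{fact}

Here stabilizers are pointwise, and an arc is \emph{unstable} if some subarc has a larger stabilizer. We will also use a consequence of B.~H.~Neumann's covering lemma: a divisible abelian group is not a finite union of cosets of proper subgroups.

\section{Parafree groups}

Let $A$ be a f.g. free group. A \emph{cut} is a partition of $\partial A$ into two nonempty clopen sets. The cuts are the nonzero elements of the finitely presented module
$$D_A=C(\partial A,\F_2)/\F_2=H^1(A;\F_2[A]).$$
Two cuts \emph{cross} if all four corners are nonempty. We need the combinatorial core of Stallings' theorem.

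\begin{fact}[\cite{Ber, DD}]\label{cuts}
Let $\mathcal Y$ be a nonempty $A$-invariant family of cuts which contains the corners of any two crossing members. Then some $y\in\mathcal Y$ crosses none of its translates. These translates are the edges of an $A$-tree with trivial edge stabilizers.
\end{fact}

\begin{proposition}\label{virtualH2}
Let $H$ be torsion-free, hyperbolic and virtually compact special. If $H^2(U;\F_2)=0$ for every finite index subgroup $U$, then $H$ is free.
\end{proposition}

\begin{proof}
By Stallings' theorem we may assume that $H$ is as in Fact~\ref{special}. The hypothesis then passes to quasiconvex subgroups, as these are virtual retracts. By induction along the hierarchy it suffices to prove the following. Let $K$ be quasiconvex, and let it be the fundamental group of a finite graph of f.g. free groups in whose Bass--Serre tree distinct edges have trivially intersecting stabilizers. Then $K$ is free.

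We argue by induction on $\sum(2\rk E-1)$, summed over the nontrivial edge groups $E$. Split each vertex group freely relative to its edge groups, delete the trivial edges, and treat the components separately. We may thus assume that there is an edge, that all edge groups are nontrivial, and that no vertex group splits freely relative to its edge groups.

Let $A$ be the stabilizer of a vertex of the tree. Each edge $h$ at this vertex has a stabilizer with limit set $\partial h\subseteq\partial A$ and module $D_h$. A cut $y$ has a restriction $y_h\in D_h$, which is nonzero exactly when $y$ separates $\partial h$. This happens for finitely many $h$, and by Fact~\ref{cuts} for at least one. Call $y$ \emph{thin} if it happens for exactly one.

\smallskip\noindent\underline{Case 1}: some vertex has a thin cut.
We simplify the graph of groups, in the manner of \cite{DF}. Let $y,y'$ be thin cuts separating $\partial h,\partial h'$. If $h\ne h'$, some corner misses both limit sets. That corner separates nothing, so it is empty. If $h=h'$ and the cuts cross, all corners are thin.

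By Fact~\ref{cuts}, $A$ therefore has a one-edge free splitting in whose tree every edge lies in the minimal subtree of exactly one incident edge stabilizer. So we can realize $K$ by a graph of finite graphs in which some edge $\varepsilon$ of a vertex graph is covered exactly once, by an edge $\tilde\varepsilon$ of an edge graph. Collapse the strip $\tilde\varepsilon\times[0,1]$ through $\varepsilon$. This replaces one vertex group and one edge group by the vertex groups of free splittings. The condition on edge stabilizers persists and the complexity drops.

\smallskip\noindent\underline{Case 2}: there are no thin cuts.
We derive a contradiction.

\smallskip\noindent{\bf Claim:} The nonzero elements of the modules $D_h$ contain finitely many $A$-orbits with the following property. For every cut $y$ and every $h_0$ there is $h\ne h_0$ such that $y_h$ lies in one of them.

\smallskip\noindent{\bf Proof (of Claim):}
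Identify each $h$ with the convex hull of $\partial h$ in a Cayley tree of $A$. By malnormality, distinct hulls overlap in diameter at most some $R$. Fix a vertex $o\in h_0$. Among the $h\neq h_0$ with $y_h\ne0$ choose one farthest from $o$, and let $x\in h$ be the point nearest to $o$. Let $\Omega$ be the clopen set of ends which leave $h$ within distance $R$ of $x$. It is disjoint from $\partial h$.

Let $h'\ne h$, and suppose that $y_{h'}\ne0$. The point of $h'$ nearest to $o$ is no farther from $o$ than $x$ is, so it projects to $x$ on $h$. Hence $\partial h'\subseteq\Omega$. Represent $y$ by a function, and let $y'$ be obtained by setting it to zero on $\Omega$. Then $y'_h=y_h$, while $y'_{h'}\in\{0,(1_\Omega)_{h'}\}$ for every $h'\ne h$. Given $(h,x)$, this leaves finitely many possibilities for $(y'_{h'})_{h'\ne h}$. As there are no thin cuts, this tuple determines $y'$, and so $y_h$. There are finitely many orbits of pairs $(h,x)$. \qed

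\smallskip
By Fact~\ref{modules}, we can choose finite quotients $\bar D_h$ of the $D_h$, equivariantly over the whole tree, in which the elements given by the Claim at both endpoints survive. No nonzero element in the image of $D_A\to\bigoplus_h\bar D_h$ is supported on a single $h$. So every $\bar D_h$ embeds in the cokernel, which is a finitely presented $A$-module. By Fact~\ref{modules} again, the cokernel has a finite quotient $M_A$ in which all the $\bar D_h$ still embed.

By separability there is a finite quotient of $K$ such that each vertex group $A$ acts on $M_A$ through its image. Replacing vertex and edge groups by their images gives a virtually free quotient $\bar K$ of $K$. Amalgamate the modules $M_A$ along the $\bar D_h$ over the Bass--Serre tree of $\bar K$. The result is a finitely presented $\bar K$-module $M$. It is nonzero because the edge maps are injective. By Mayer--Vietoris,
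$$H^2(K;\F_2[K])=\Big(\bigoplus_{h}D_h\Big)\Big/\sum_A\operatorname{im}D_A ,$$
with sums over the edges and vertices of the tree of $K$. So this module maps onto $M$, and hence onto a nonzero finite module. Let $U$ be the kernel of the action on the latter. Since $K$ has a finite $2$-dimensional classifying space, $H^2(U;\F_2)=H^2(K;\F_2[K])_U\ne0$, a contradiction.
\end{proof}

\begin{corollary}\label{free}
A f.g. parafree group $H$ of rank $r$ whose profinite completion is generated by $r$ elements is free.
\end{corollary}

\begin{proof}
By Fact~\ref{parafree}, $\chi(H)=1-r$. If $U$ has index $m$, Schreier's formula gives $\dim H^1(U;\F_2)\le1+m(r-1)=1-\chi(U)$. Thus $H^2(U;\F_2)=0$.
\end{proof}

\section{Virtually free quotients}\label{quotients}

\begin{convention}
From now on $G$ is a graph product over a chordal graph $\Gamma$, with a fixed clique tree. By the results quoted above we may assume that $\Gamma$ is not complete. In the \emph{Artin case}, $G_v=T_v=\Z$ for all $v$. In the \emph{Coxeter case}, each $G_v$ is irreducible affine, with translation lattice $T_v$ of rank at least $2$. We let $\Lambda\le\wh G$ be a f.g. subgroup with $\wh\Lambda=\wh G$. We write $\pi:\wh G\to\prod_v\wh G_v$ for the natural map, and put $\Lambda^0=\Lambda\cap\pi^{-1}(\prod_v\wh T_v)$. For a clique $X$ put $T_X=\prod_{v\in X}T_v$. Finally, $s_C$ is the sum of $\rk T_v$ over the simplicial $v\in C$.
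\end{convention}

\subsection{First cohomology}

\begin{lemma}\label{H1}
Let $W$ be a finite-dimensional complex representation of a finite quotient of $\wh G$. Then
$$\dim H^1(\Lambda;W)=\dim W^G+\sum_e\dim W^{G_{S_e}}-\sum_C\dim W^{G_C}+\sum_v\dim\Hom_{G_{\st v}}(T_v,W).$$
\end{lemma}

\begin{proof}
The left side is determined by the abelianization of an open normal subgroup, as a module, so we may compute it for $G$. For a clique $X$ we have $H^1(G_X;W)=\bigoplus_{v\in X}\Hom_{G_X}(T_v,W)$. In the Mayer--Vietoris sequence of the clique tree, the terms of degree $0$ give the first three summands. The cliques containing $v$ span a subtree and generate $G_{\st v}$, so the kernel in degree $1$ gives the last.
\end{proof}

In the Artin case, $\Lambda^{ab}$ is a lattice with $\Lambda^{ab}\otimes\wh\Z=\wh\Z^{\Gamma}$. Call a set $X$ of vertices \emph{rational} if $\wh\Z^X$ is the closure of a subgroup of $\Lambda^{ab}$.

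\begin{lemma}\label{rational}
In the Artin case every separator $S$ is rational.
\end{lemma}

\begin{proof}
Put $z(\psi)=\dim Z^1(\Lambda;\psi)$ for a character $\psi$, and $k=1+\#\{e:S_e\subseteq S\}$. The set $\{z\ge k\}$ is Zariski closed in $\Hom(\Lambda,\mathbb C^*)$. By Laurent's theorem \cite{Lau}, its torsion points are those of finitely many torsion cosets of subtori contained in it.

Let $\mathcal X$ be the divisible group of torsion characters trivial on $S$. No star and no maximal clique lies in $S$. So Lemma~\ref{H1} gives $z(\psi)=k$ when $\psi$ is trivial on exactly the vertices of $S$, and $z(\psi)<k$ when it is trivial on only a proper subset of them. By Neumann's lemma, $\mathcal X$ lies in the torsion group $\mathcal X'$ of one of the subtori, on which $z\ge k$. If $\mathcal X'\ne\mathcal X$, the same lemma gives $\psi\in\mathcal X'$ nontrivial on $S$ and on each vertex outside $S$. Then $z(\psi)<k$, which is impossible.
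\end{proof}

\begin{definition}\label{defspecial}
In the Artin case, a maximal clique $C$ with $s_C\ge2$ is \emph{special} if $\Lambda$ has a subgroup $E_C$ whose closure is conjugate to an open subgroup of $R_C$, where $R_C$ is a direct summand of $\wh G_C$ with quotient $\wh\Z$ containing the non-simplicial vertices of $C$.
\end{definition}

Fix such an $E_C$ for every special $C$. The group $\mathrm{GL}_{s_C}(\wh\Z)$ acts on $\wh G$ through the simplicial vertices of $C$, fixing all other vertices. After changing the identification $\wh\Lambda=\wh G$, we may therefore assume that $R_C=\wh G_{C\setminus\{u_C\}}$ for a simplicial vertex $u_C$. Let $\Gamma_\infty$ consist of these $u_C$ and of the simplicial vertices of the cliques with $s_C=1$. In the Coxeter case put $\Gamma_\infty=\emptyset$. Define
$$B_n=G/\langle\!\langle\, nT_v : v\notin\Gamma_\infty\,\rangle\!\rangle .$$
This graph product is a tree of virtually cyclic groups with finite edge groups, so it is virtually free. We write $B_{n,X}$ for the image of $G_X$, and $K_n$ for the image in $\wh{B_n}$ of a subgroup $K\le\Lambda$.

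Unless we say otherwise, $n$ ranges over the factorials which are at least $3$ and divisible by the indices of the open subgroups in Definition~\ref{defspecial}. Then $\wh G=\varprojlim\wh{B_n}$.

\subsection{The images of $\Lambda$}

\begin{lemma}[cf. \cite{Jai}]\label{luck}
Let $H$ be f.g. and residually torsion-free nilpotent, and let $M$ be a f.g. $\Q[H]$-module. Then $\dim M_{U_i}/[H:U_i]$ has the same limit along all descending chains of finite index normal subgroups with trivial intersection.
\end{lemma}

\begin{proof}
We show that the limit is the infimum over all finite index normal subgroups $U$. Given $U$, choose a finitely presented $\Z[H]$-module $M'$ and a surjection $M'\otimes\Q\to M$ which is bijective on $U$-coinvariants. Choose a prime $\ell$ such that $M'_U$ has no $\ell$-torsion. The group $U$ is residually $\ell$. If $U'\trianglelefteq U$ has $\ell$-power index, Nakayama's lemma gives $\dim(M'\otimes\F_\ell)_{U'}\le[U:U']\dim M_U$. So along the lower $\ell$-central series of $U$, the limit for $M'\otimes\Q$ is at most $\dim M_U/[H:U]$. By L\"uck's approximation theorem \cite{Luck}, the limit for $M'\otimes\Q$ does not depend on the chain. It bounds the upper limit for $M$.
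\end{proof}

\begin{proposition}\label{Ln}
The group $\Lambda_n$ is virtually free, and $\wh{\Lambda_n}=\wh{B_n}$.
\end{proposition}

\begin{proof}
The kernel $F$ of $B_n\to\prod_{v\notin\Gamma_\infty}G_v/nT_v$ is free, say of rank $r$. Let $\mathbf B$ be the quotient of $\wh{B_n}$ in which $\wh F$ is replaced by its maximal pro-$2$ quotient $\mathbf F$. Let $L$ be the image of $\Lambda$ in $\mathbf B$, and put $H=L\cap\mathbf F$. This group is f.g., dense in $\mathbf F$, and residually torsion-free nilpotent. We claim that $\wh G\to\wh L$ factors through $\wh{B_n}$.

Let $(U_i)$ be the chain in $H$ induced by a basis of open normal subgroups of $\mathbf B$, and let $U\trianglelefteq L$ have finite index. Put $Q_i=L/(U\cap U_i)$. Apply Lemma~\ref{luck} to $\Q[L]\otimes_\Lambda I$, where $I$ is the augmentation ideal of $\Lambda$. It shows that
$$\beta=\lim_i\ \dim H^1(\Lambda;\mathbb C[Q_i])/|Q_i|$$
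does not depend on $U$. We compute $\beta$ by Lemma~\ref{H1}.

Let $X$ be a clique disjoint from $\Gamma_\infty$. The image of $G_X$ in $Q_i$ has order $b_Xk_X$, where $b_X=|B_{n,X}|$ and $k_X$ is the order of the image of $nT_X$. Put $\delta_X=1-\lim_i1/k_X$. Since $B_n$ embeds in $\mathbf B$, the cliques meeting $\Gamma_\infty$ and the links of non-simplicial vertices have images of unbounded order, and their terms vanish in the limit. The simplicial vertices of any other maximal clique $C$ contribute $s_C/(b_Ck_C)$ in total. Thus
$$\beta=\sum_e\frac{1-\delta_{S_e}}{b_{S_e}}+\sum_{C\cap\Gamma_\infty=\emptyset}\frac{(s_C-1)(1-\delta_C)}{b_C}.$$
For $U=L$ all the $\delta_X$ vanish. Hence for every $U$,
$$0=\sum_e\frac{\delta_{S_e}}{b_{S_e}}+\sum_{C\cap\Gamma_\infty=\emptyset}\frac{(s_C-1)\,\delta_C}{b_C}.$$
Only the cliques with $s_C=0$ give negative terms. Such a clique is the union of the separators at it, so $k_C\le\prod k_{S_e}$ and $\delta_C\le\sum\delta_{S_e}$, over the edges $e$ at $C$. Also $b_C\ge3b_{S_e}$. As each edge has two endpoints, the negative terms cancel at most two thirds of the first sum. So every $\delta_{S_e}$ is zero, and so is every $\delta_C$ with $s_C\ge2$.

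This shows that $nT_v$ dies in $\wh L$ for all $v\notin\Gamma_\infty$, except perhaps for the simplicial vertices of a special clique $C$. But $E_C$ meets a conjugate of $nR_C$ in a dense subgroup, and this subgroup dies in $L$. The claim follows.

Therefore $\wh H$ is a quotient of $\wh F$. Since $H$ is dense in $\mathbf F$, we get $H^{ab}\cong\Z^r$. Lifts of a basis generate every nilpotent quotient of $H$ and freely generate $\mathbf F$, so $H$ is parafree of rank $r$. By Corollary~\ref{free} it is free. The surjection $\wh F\to\wh H$ is then bijective, so $\wh L=\wh{B_n}$. As $L$ is residually finite, $L=\Lambda_n$.
\end{proof}

\subsection{Elementary subgroups}

Call $K\le\Lambda$ \emph{bounded} if all $K_n$ are finite, and \emph{elementary} if all $K_n$ are finite or two-ended. For the latter it suffices that all $K_n$ be virtually solvable. For a finite $P\le\Lambda_n$ put $\|P\|=|P\cap\Lambda^0_n|$.

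The description of centralizers in graph products, together with Fact~\ref{vfree}(4), gives for every positive integer $n$:
\begin{enumerate}
\item[$(*)$] if $X$ is a clique and $x\in B_{n,X}$ has all coordinates nontrivial, then the centralizer of $x$ in $\wh{B_n}$ lies in the closure of $B_{n,X}\times B_{n,\lk X}$.
\end{enumerate}

\begin{lemma}\label{elementary}\
\begin{enumerate}[(1)]
\item Let $K$ be bounded. Then $\pi$ is injective on $K$, the group $K$ is f.g. and virtually abelian, and its closure is $\wh K$. If $K\cap\Lambda^0$ has rank $k$, then $n^k/c\le\|K_n\|\le n^k$ for some $c$ independent of $n$.
\item An unbounded elementary group $K$ has a bounded normal subgroup $K^b$ with quotient $\Z$ or $D_\infty$. Elementary groups satisfy the ascending chain condition.
\item If $E\subsetneq K$ are elementary, then $E_n\ne K_n$ for large $n$.
\item Elementary subgroups of $\Lambda^0$ are abelian.
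\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of $\ker\pi$ in $\wh{B_n}$ lies in the torsion-free group $\wh F$. So $K$ embeds in the f.g. virtually abelian group $\pi(\Lambda)$, and $K\cap\Lambda^0$ embeds in $H_1(\Lambda^0)$. The kernel of $\Lambda^0\to\Lambda_n$ maps into $nH_1(\Lambda^0)$, and the finite subgroups of $\Lambda^0_n$ have exponent dividing $n$. The remaining assertions follow.

(2) For large $n$ the maps between the two-ended groups $K_n$ have finite kernels. Let $K^b$ be the common preimage of their maximal finite normal subgroups. In particular elementary groups are f.g. An ascending union of them is elementary, which gives the chain condition.

(3) For large $n$ the kernel of $K\to K_n$ lies in $K^b$, where we put $K^b=K$ if $K$ is bounded. If $E_n=K_n$ for all $n$, then $EK^b=K$ and $E\cap K^b$ is dense in $K^b$. By (1), $E=K$.

(4) Let $K\le\Lambda^0$ be elementary. Then $K\cap\ker\pi$ is torsion-free, contains $[K,K]$, and meets $K^b$ trivially. So $K$ is abelian unless $K/K^b\cong D_\infty$. In that case some $c\ne1$ in $\ker\pi$ is inverted by an element $x\in K$ with $\langle x\rangle$ bounded. Fix $n$ such that $c$ survives in $\Lambda_n$. After conjugation, the image of $x$ in $\wh{B_{2n}}$ lies in $T_C/2nT_C$ for a clique $C$. The support $X$ of $x^2$ there equals the support of $x$ in $B_n$. Since $c$ commutes with $x^2$ and $\pi(c)=1$, $(*)$ puts the image of $c$ in the closure of $B_{n,\lk X}$. So $c$ commutes with $x$ in $\Lambda_n$, where it has infinite order. This is a contradiction.
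\end{proof}

\section{Splittings}\label{splittings}

Call a decomposition $\mathcal G$ of $\Lambda$ as a finite graph of groups \emph{admissible} if its edge groups are elementary and each $E_C$ is conjugate into a vertex group. Its vertex groups are then f.g. Let $\mathcal G_n$ be the graph of the images in $\Lambda_n$ of its vertex and edge groups.

\subsection{Passing to the quotients}

\begin{proposition}\label{descent}
If $\mathcal G$ is admissible, then $\pi_1(\mathcal G_n)\to\Lambda_n$ is an isomorphism.
\end{proposition}

\begin{proof}
For an open normal subgroup $U$ of $\wh G$, let $\Pi_U$ be the profinite completion of the fundamental group of the graph of images in $\wh G/U$. There are compatible maps $\wh G\to\Pi_U\to\wh G/U$, and the second has free profinite kernel.

\smallskip\noindent{\bf Claim:} For $v\notin\Gamma_\infty$, the image of $\wh T_v$ in every $\Pi_U$ is finite.

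\smallskip\noindent{\bf Proof (of Claim):}
Since $\Pi_U$ is virtually torsion-free, it suffices to treat $T_v\otimes\Z_q$ for each prime $q$. The pro-$q$ subgroups of $\Pi_U$ are virtually free pro-$q$, so the abelian ones are virtually procyclic. Suppose that the image is infinite for some $U_0$, and hence for all $U\le U_0$.

\smallskip\noindent\underline{Case 1}: $G_v$ is affine.
Then $T_v\otimes\Q_q$ has a one-dimensional quotient as a $G_v$-module. But the reflection representation is absolutely irreducible, of dimension at least $2$.

\smallskip\noindent\underline{Case 2}: $G_v=\Z$ and $v$ is not simplicial.
Then $\wh G_{\lk v}$ contains a nonabelian free pro-$q$ group $\Sigma$. The image of $\Z_q\times\Sigma$ in $\Pi_U$ is virtually free pro-$q$ with infinite centre, so its centre has finite index. By Schur's theorem the image of $[\Sigma,\Sigma]$ is finite, and by Fact~\ref{vfree}(3) it is conjugate into an edge group. By compactness, $[\Sigma,\Sigma]$ is conjugate into the closure of an edge group of $\mathcal G$. That closure is virtually abelian, a contradiction.

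\smallskip\noindent\underline{Case 3}: $G_v=\Z$ and $v\in C$ is simplicial.
Here $s_C\ge2$. If $C$ is special, then $E_C$ has finite image, hence so do $R_C$ and $\wh T_v$. So $C$ is not special. The image of $\Z_q^C$ in $\Pi_{U_0}$ is $\Z_q$ modulo torsion. Let $K$ be the kernel of the resulting map $\Z_q^C\to\Z_q$. By Case~2 it contains the non-simplicial coordinates. Its image in each $\Pi_U$, for $U\le U_0$, is finite with infinite normalizer. As before, $K$ lies in a conjugate $\bar E$ of the closure of an edge group $E$.

Since $s_C\ge2$, some element of $K$ has a nonzero simplicial coordinate. By $(*)$ its centralizer is $\wh G_C$. As $E$ is abelian, $\bar E\le\wh G_C$, so $E$ embeds in $\Lambda^{ab}$. Its rank is $|C|-1$, because $\bar E$ contains $K$ and has finite image in $\Pi_{U_0}$. Let $R$ be its saturation in $\Lambda^{ab}$. Then $R\otimes\Z_q=K$. By Lemma~\ref{rational}, $R$ therefore contains $\Lambda^{ab}\cap\wh\Z^{S}$, and so its closure contains $\wh\Z^S$, for each separator $S\subseteq C$. Thus $C$ is special, a contradiction. \qed

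\smallskip
Now let $U$ contain the kernel of $\wh G\to\wh{B_n}$. For $v\notin\Gamma_\infty$, the image of $nT_v$ in $\Pi_U$ is finite and dies in $\wh G/U$, so it is trivial. Hence $\Lambda\to\pi_1(\mathcal G_n)\to\Pi_U$ factors through $\Lambda_n$. The edge groups of $\mathcal G_n$ are separable in $\Lambda_n$, so a reduced word of $\pi_1(\mathcal G_n)$ remains reduced for a suitable such $U$. Thus the surjection $\Lambda\to\pi_1(\mathcal G_n)$ factors through $\Lambda_n$.
\end{proof}

\subsection{Splitting over bounded subgroups}

The following variant of the theorems of Shenitzer and Swarup (see \cite{Tou}) keeps track of the edge groups.

\begin{lemma}\label{unfold}
Let $B$ act on a tree $T$ with finite edge stabilizers. Let $S$ be the tree of a one-edge splitting of $B$ over a two-ended group $E$ which is not elliptic in $T$. Then $B$ acts without a fixed point on a tree whose edge stabilizers are conjugate to finite subgroups of $E$, in which $E$ is elliptic, and in which every element elliptic in both $S$ and $T$ is elliptic.
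\end{lemma}

\begin{proof}
The stabilizer of each edge $\varepsilon$ of $S$ has an axis $\ell_\varepsilon$ in $T$. Fix an edge $y$ of one of these axes. There are finitely many orbits of pairs consisting of $\varepsilon$ and an edge of $\ell_\varepsilon$, and $y$ has finite stabilizer. So only finitely many $\varepsilon$ satisfy $y\subseteq\ell_\varepsilon$. Let $w$ be a leaf of their convex hull, let $\varepsilon$ be the only such edge at $w$, and let $V$ be the stabilizer of $w$.

Collapse all edges of $T$ outside $Vy$, obtaining a $V$-tree $T'$. Each edge of $T'$ lies in the image of exactly one axis $\ell_{g\varepsilon}$ with $g\varepsilon\in V\varepsilon$. The axes of the other edges at $w$ collapse to points. So the incidence graph between these lines and the vertices of $T'$ is a $V$-tree $R$. In it the stabilizers of all edges at $w$ are elliptic, as is every element of $V$ elliptic in $T$. The edge stabilizers of $R$ are finite subgroups of conjugates of $E$.

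The group $V$ fixes no vertex of $T'$. If it fixed $\varepsilon$, all edges at $w$ would have the axis $\ell_\varepsilon$. Then $w$ would have valence one, which is impossible. So $V$ has no fixed point in $R$. Refine $S$ at the orbit of $w$ using $R$, and collapse the edges of $S$.
\end{proof}

For a f.g. unbounded $V\le\Lambda$ and large $n$, let $m_n(V)$ be the least value of $\|P\|$ over the finite groups $P$ over which $V_n$ splits.

\begin{proposition}\label{key}
Let $V$ be an unbounded vertex group of an admissible decomposition with bounded edge groups. The decomposition has an admissible refinement by a one-edge splitting of $V$ over a bounded group $E$. If $V$ is not elementary, we can arrange that $\|E_n\|\le m_n(V)$ for infinitely many $n$.
\end{proposition}

\begin{proof}
A splitting of $V$ over an elementary group gives an admissible refinement as soon as it is relative to a certain finite family $\mathcal H$ of bounded subgroups: the incident edge groups and suitable conjugates of the $E_C$. If $V$ is elementary, split it over $V^b$. Assume from now on that it is not.

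Fix a nonprincipal ultrafilter on the set of indices $n$, to which ``almost all'' refers. Call a $V_n$-tree \emph{narrow} if it has no fixed point and its edge stabilizers $P$ are finite with $\|P\|\le m_n(V)$. Call $\mathcal F\subseteq V$ \emph{feasible} if, for each finite $\mathcal F_0\subseteq\mathcal F$ and almost all $n$, some narrow tree makes every element of $\mathcal F_0$ elliptic. By Zorn's lemma there is a maximal feasible set $\mathcal F$. As it is countable, we can choose narrow trees $\mathcal T_n$ such that each element of $\mathcal F$ is elliptic in almost all of them.

Rescale $\mathcal T_n$ by the minimal displacement $\lambda_n$ of a fixed generating set of $V$, and base it at a minimizing point. Let $\mathcal T$ be the minimal subtree of the ultralimit. Then $V$ has no fixed point in $\mathcal T$, whereas the elements of $\mathcal F$ and all bounded subgroups do. Call $g\in V$ \emph{hyperbolic} if it is so in almost all $\mathcal T_n$.

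Let $K$ be the stabilizer of an arc of $\mathcal T$, and approximate the arc by segments in $\mathcal T_n$. Each element of $K$ acts on the middle third of the segment as a translation by $o(\lambda_n)$. (If $\lambda_n$ stays bounded, it fixes an edge.) So finitely many commutators of $K$ fix a common edge for almost all $n$. Hence $[K,K]$ is bounded and $K$ is elementary. By Lemma~\ref{elementary}, Fact~\ref{rips} applies.

If $K$ contains no hyperbolic element, then $K_n$ fixes an edge of almost every $\mathcal T_n$. So $K$ is bounded and $\|K_n\|\le m_n(V)$ for almost all $n$. This is the case for the stabilizer of a tripod. It is also the case for an unstable arc. Indeed, suppose that $g\in K$ is hyperbolic, and let $K'$ stabilize a subarc. The two-ended group $K'_n$ preserves the axis of $g$, and each element of $K'$ translates along it by $o(\lambda_n)$. So $K'$ fixes the whole arc. We are therefore done in alternative (1) of Fact~\ref{rips}.

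In alternative (2) there is no axial component. Its stabilizer would be elementary, and by Lemma~\ref{elementary}(2) an elementary group has discrete orbits on an invariant line. An edge of a simplicial component gives a splitting of $V$ over an arc stabilizer $E$. A Seifert component gives a splitting dual to an essential simple closed geodesic of the orbifold, as in \cite[Section 5]{Gui}. In that case $E$ is two-ended modulo a subgroup which fixes an arc, so it is elementary, and it contains a hyperbolic element because the foliation is arational. In both cases the point stabilizers of $\mathcal T$ are elliptic in the splitting. If $E$ contains no hyperbolic element, we are done.

Suppose then that $g\in E$ is hyperbolic, so that $g\notin\mathcal F$. By Proposition~\ref{descent}, applied to the refined decomposition, the splitting induces a decomposition of $V_n$ over $E_n$. It is nontrivial for large $n$, by Lemma~\ref{elementary}(3). Let $\mathcal F_0\subseteq\mathcal F$ be finite. For almost all $n$, Lemma~\ref{unfold} gives a $V_n$-tree without a fixed point in which the elements of $\mathcal F_0\cup\{g\}$ are elliptic. Its edge stabilizers are conjugate to finite groups $P\le E_n$. By Lemma~\ref{elementary}(4), $P\cap\Lambda^0_n$ commutes with a power of $g$. It therefore fixes the axis of $g$ in $\mathcal T_n$ pointwise, so $\|P\|\le m_n(V)$ and the new tree is narrow. Thus $\mathcal F\cup\{g\}$ is feasible, contradicting maximality.
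\end{proof}

\begin{theorem}\label{structure}
The group $\Lambda$ has a reduced admissible decomposition in which all vertex groups are bounded.
\end{theorem}

\begin{proof}
Start from the trivial decomposition and apply Proposition~\ref{key} as long as some vertex group is unbounded. Suppose that this never stops. Splitting an elementary group leaves bounded vertex groups. So K\"onig's lemma gives non-elementary groups $V^1\supset V^2\supset\cdots$, where $V^{i+1}$ is a vertex group of the chosen splitting of $V^i$ over $E^i$. The ranks of the $E^i\cap\Lambda^0$ are bounded by the rank of $\pi(\Lambda^0)$. After discarding some initial terms, we may assume that the largest of them, $k$, occurs for $i=1$.

By Proposition~\ref{descent} and Lemma~\ref{elementary}(3), $V^i_n$ splits over $E^i_n$ for large $n$, with vertex group $V^{i+1}_n$. A virtually free group properly containing $E^i_n$ has Euler characteristic at most $1/(2|E^i_n|)$. Hence
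$$-\chi(V^i_n)\ \ge\ -\chi(V^{i+1}_n)+\frac1{2|E^i_n|}\ \ge\ -\chi(V^{i+1}_n)+\frac1{2[\Lambda:\Lambda^0]\,n^k}.$$
Infinite virtually free groups have $\chi\le0$. Summing over any finite number of indices $i$, we see that $-n^k\chi(V^1_n)\to\infty$.

On the other hand, $V^1$ is a vertex group of a fixed admissible decomposition $\mathcal G$. A maximal finite subgroup of $V^1_n$ either equals the stabilizer of an incident edge, or fixes only one vertex of the tree of $\mathcal G_n$. Those of the second kind are maximal finite in $\Lambda_n$, and their conjugacy classes stay distinct there. By Proposition~\ref{Ln} and Fact~\ref{vfree}(2), $\Lambda_n$ has no more such classes than $\Gamma$ has maximal cliques. So the number of vertices of a reduced graph of finite groups for $V^1_n$ is bounded independently of $n$. Its first Betti number is at most $\rk V^1$, so its number of edges is at most a constant $c$. Thus, for infinitely many $n$,
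$$-\chi(V^1_n)\le \frac{c}{m_n(V^1)}\le \frac{c}{\|E^1_n\|}\le \frac{c'}{n^k},$$
by Lemma~\ref{elementary}(1). This is a contradiction. So the process stops, and we collapse edges until the decomposition is reduced.
\end{proof}

\section{Rigidity}\label{rigidity}

Let $Y$ be the graph of groups given by Theorem~\ref{structure}, with vertex groups $\Lambda_y$ and edge groups $\Lambda_f$. By Proposition~\ref{descent}, $\Lambda_n$ is the fundamental group of the graph of finite groups $Y_n$, which is reduced for large $n$. Fact~\ref{vfree}(2) has the following consequence:
\begin{enumerate}
\item[$(**)$] if subgroups of the groups of $Y_n$ at $y$ and $y'$ are conjugate in $\wh{B_n}$, then $Y$ has an embedded path from $y$ to $y'$ along which every group of $Y_n$ contains a conjugate of them.
\end{enumerate}
Indeed, they are conjugate in $\Lambda_n$, so one of them fixes a path between lifts of $y$ and $y'$.

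\subsection{Coxeter groups}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Since $\Lambda^{ab}$ is finite, $Y$ is a tree. The maximal finite subgroups of $B_n$ are the conjugates of the $B_{n,C}$. So there is a bijection $y\mapsto C(y)$ onto the maximal cliques such that $(\Lambda_y)_n$ is conjugate to $B_{n,C(y)}$. It is independent of large $n$, as one sees by applying $\pi$. By Lemma~\ref{elementary}(1), $\pi$ identifies $\wh{\Lambda_y}$ with $\wh G_{C(y)}$.

Apply $(**)$ to the copies of $B_{n,C(y)\cap C(y')}$. It shows that every clique on the path from $y$ to $y'$ contains $C(y)\cap C(y')$, so $Y$ is a clique tree of $\Gamma$. For an edge $f$ joining $y$ and $y'$, it also shows that $\pi(\Lambda_f)$ is dense in $\wh G_{C(y)\cap C(y')}$.

By \cite[Theorem 1.1]{CHMVa}, $\Lambda_y\cong G_{C(y)}$. Each $\wh G_v$ is centreless and directly indecomposable. Indeed, a normal subgroup not contained in $\wh T_v$ contains an open subgroup of $\wh T_v$, by irreducibility, so a complementary direct factor would lie in $\wh T_v$ and be central. Direct decompositions of centreless groups into indecomposable factors are unique. Hence
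$$\Lambda_y=\prod_{v\in C(y)}\Lambda_{y,v},\qquad\text{where }\Lambda_{y,v}=\Lambda_y\cap\pi^{-1}(\wh G_v).$$
The group $\Lambda_{y,v}$ has completion $\wh G_v$, so it is isomorphic to $G_v$ by \cite{PS}.

Subgroups of $\Lambda_y$ are closed in its profinite topology. So $\Lambda_f$ is the product of the $\Lambda_{y,v}$ over $v\in C(y)\cap C(y')$, and $\Lambda_{y,v}=\Lambda_{y',v}$ for these $v$. Thus $Y$ is the tree of groups which a clique tree of $\Gamma$ associates to the graph product of the $G_v$. We conclude that $\Lambda\cong G$.
\end{proof}

\subsection{Right-angled Artin groups}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By \cite{KW} it suffices to show that $\Lambda$ is a right-angled Artin group. Each vertex or edge group of $Y$ embeds in $\Lambda^{ab}$. Call its image the \emph{label} $P_y$ or $P_f$. Put $\Gamma'=\Gamma\setminus\Gamma_\infty$.

\smallskip\noindent\emph{Step 1: the vertex labels.}
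A finite subgroup of $\wh{B_n}$ is conjugate into $B_{n,X}$ for a clique $X$ of $\Gamma'$. So its conjugacy class is determined by its image in the abelianization. Apply $(**)$ and choose a path which works for infinitely many $n$. We find that any two vertices $y,y'$ are joined by an embedded path all of whose labels contain $P_y\cap P_{y'}$. As $Y$ is reduced, the vertex labels are pairwise incomparable.

By Fact~\ref{vfree}(2), each closure $\bar P_y$ lies in $\wh\Z^X$ for some maximal clique $X$ of $\Gamma'$, and each such $\wh\Z^X$ lies in some $\bar P_y$. Thus the vertices of $Y$ correspond bijectively to the maximal cliques $X_y$ of $\Gamma'$, with $\bar P_y=\wh\Z^{X_y}$.

\smallskip\noindent\emph{Step 2: the edge labels.}
A torsion character $\psi$ factors through $\wh{B_n}$ for large $n$, and then
$$\dim H^1(\Lambda_n;\psi)-\dim H^0(\Lambda_n;\psi)=\#\{f:\psi(P_f)=1\}-\#\{y:\psi(P_y)=1\}.$$
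The left side can also be computed in $B_n$, which is a graph of finite groups $B_{n,X}$. So $\#\{f:\psi(P_f)=1\}$ depends only on the support $\{v:\psi(v)\ne1\}$.

Call $f$ \emph{bad} if $\bar P_f$ is not of the form $\wh\Z^X$. The number of bad $f$ with $\psi(P_f)=1$ also depends only on the support. Suppose that bad edges exist, and let $J$ be a maximal support for which this number is positive. By Neumann's lemma, the annihilator of a single bad label contains all torsion characters supported in $J$. By maximality of $J$ it contains no others, so that label is not bad after all. Hence $\bar P_f=\wh\Z^{X_f}$ for some set $X_f$, for every edge $f$.

\smallskip\noindent\emph{Step 3: a basis.}
Rational sets are closed under unions and intersections. For a rational set $X$ put $P(X)=\Lambda^{ab}\cap\wh\Z^X$. Let $Z_v$ be the least rational set containing $v$, and let $[v]=\{w:Z_w=Z_v\}$. Then $Z_v\setminus[v]$ is rational, and $P(Z_v)/P(Z_v\setminus[v])$ is free abelian of rank $|[v]|$. Lift a basis of it to elements $x_w$, $w\in[v]$. By induction on $|X|$, the $x_w$ with $w\in X$ form a basis of $P(X)$ for every rational $X$. This applies in particular to every label.

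\smallskip\noindent\emph{Step 4: a spanning tree.}
Give the edge $f$ the weight $|X_f|$, and let $Y^0$ be a spanning tree of maximal weight. Let $a_v$ be the number of vertices $y$ with $v\in X_y$. The edges $f$ of $Y^0$ with $v\in X_f$ form a forest on these vertices. So the weight of $Y^0$ is at most $\sum_{v\in\Gamma'}(a_v-1)$, with equality exactly when all these forests are connected.

A clique tree of $\Gamma'$, weighted by the sizes of its separators, attains this value. By Step~1, the endpoints of any of its edges of weight at least $j$ are joined in $Y$ by edges of weight at least $j$. By the greedy algorithm, $Y^0$ has at least as many edges of weight at least $j$ as the clique tree, for every $j$. So equality holds.

It follows that $\pi_1(Y^0)$ is the right-angled Artin group of $\Gamma'$, on generators corresponding to the $x_v$. Each remaining edge $f$ adds a stable letter, subject only to commuting with the $x_v$ for $v\in X_f$. Hence $\Lambda$ is a right-angled Artin group.
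\end{proof}

\end{document}
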